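\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_{(\ell)}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\Kt}{\widetilde{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
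\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Generators of algebras with free modules of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a smooth algebra of dimension $d$ over a field. If its module of differentials is free, then the conormal
module of every presentation of $R$ is stably free, and the theory of projective modules offers no obstruction to
generating $R$ by $d+1$ elements. We show that the number of generators required can nevertheless exceed $d$ by a fixed
proportion of $d$.

Specifically, for every $\epsilon>0$ and every sufficiently large $d$, we construct a smooth complex affine variety of
dimension $d$ with trivial tangent bundle that admits no embedding in $\A^N$ for $N \le (9/8-\epsilon)d$. The
underlying smooth manifold embeds in $\C^{d+1}$. The construction works over every infinite field, with a smaller
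constant in characteristic $3$. The obstruction is a congruence for Euler characteristics on a compactification, and its
size is governed by the Bernoulli numbers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Suppose $k$ is a field and $R$ is the coordinate ring of a smooth affine $k$-variety of dimension $d$. A presentation
$R=k[x_1,\dots,x_N]/I$ gives rise to an isomorphism of $R$-modules
\begin{equation}\label{eq:conormal}
 I/I^2 \oplus \Omega_{R/k} \cong R^N .
\end{equation}
In particular, if $\Omega_{R/k}$ is free, then the conormal module $I/I^2$ is stably free of type $(N,N-d)$.

Adjoining a redundant generator to the presentation adds a free summand of rank $1$ to $I/I^2$. The problem of
finding free summands of stably free modules is therefore a linearization of the problem of shortening presentations of
algebras. Much is known about the linear problem. Raynaud \cite{Raynaud} found necessary conditions for the universal
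stably free module of type $(N,N-1)$ to have a free summand of a given rank. Gant and Williams showed that these
conditions are sufficient, first for summands of small rank \cite{GW1}, and then in general for rings containing
$\overline{\Q}$ \cite{GW2}. In their theorems, algebra and topology give the same answer.

This paper is about the nonlinear problem. We ask whether it is controlled by its linearization, and whether it too has
the answer that topology predicts. Write $e(R)$ for the least number of generators of $R$ as a $k$-algebra, and
$\mu(\Omega_{R/k})$ for the least number of generators of the module of differentials. Then
$e(R)\ge \mu(\Omega_{R/k})$, by \eqref{eq:conormal}. The following summarizes \cite{Holme, Kaliman, Srinivas} and
\cite{BMS}.

\begin{theorem*}[Holme, Kaliman, Srinivas; Bloch--Murthy--Szpiro]
 Let $k=\C$. Then $e(R)\le 2d+1$. For each $d\ge 1$ there is an $R$ for which equality holds.
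\end{theorem*}

The lower bound here is module-theoretic. In the examples of \cite{BMS}, and in their adaptation in \cite{FvS}, the
top Segre class of $\Omega_{R/k}$ is nonzero. Thus $\mu(\Omega_{R/k})=2d$, and $e(R)$ exceeds this by only $1$. It is
also classical that a smooth affine curve with free differentials need not be planar \cite{Sathaye}, which gives an
excess of $2$. We know of no earlier construction over an algebraically closed field in which
$e(R)-\mu(\Omega_{R/k})$ is unbounded.

We show that this difference can grow linearly with the dimension. The statement below is the algebraic form of
Theorem \ref{th:main}.

\begin{theorem*}
 Let $k$ be an infinite field of characteristic other than $3$, and let $\epsilon>0$. For every sufficiently large $d$
 there is a smooth $k$-algebra $R$, a domain of dimension $d$, such that
 \[ \Omega_{R/k}\cong R^d \qquad\text{and}\qquad e(R) > \Big(\frac98-\epsilon\Big)d . \]
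 In characteristic $3$, the same holds with $25/24$ in place of $9/8$.
\end{theorem*}

Since $e(R)\le 2d+1$, the linear order of growth cannot be improved.

\begin{remark}
 These rings are complete intersections. Choose a presentation with $N>2d$. The module $I/I^2$ is stably free of rank
 greater than $d$, and so is free \cite[\S 9]{Bass}. Lift a basis to $g_1,\dots,g_{N-d}\in I$. These elements generate
 $I$ after some $h\equiv 1 \pmod I$ is inverted, so that
 \[ R\cong k[x_1,\dots,x_N,z]/(g_1,\dots,g_{N-d},\,zh-1). \]
 The theorem says that, however the variables are chosen, the number of equations grows linearly with $d$.
\end{remark}

\subsection*{Geometry}

Let $X$ be a smooth affine variety of dimension $d$ with trivialized tangent bundle. The differential of an embedding
$X\to\A^N$ is a map from $X$ to the variety of $d$-frames in $\A^N$, which is $\A^1$-equivalent to the Stiefel variety
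$V_d(\A^N)=\GL(N)/\GL(N-d)$. Maps to this variety exist as soon as $N\ge d$. One is led to the following.

\begin{question}\label{qu:main}
 Does every smooth affine variety of dimension $d$ with trivial tangent bundle, over an algebraically closed field,
 embed in $\A^{d+c}$ for some $c$ independent of $d$? Failing that, may one take $c=o(d)$?
\end{question}

The topological analogue holds with $c=1$. By the Andreotti--Frankel theorem, $X(\C)$ is diffeomorphic to arbitrarily
small neighbourhoods of a finite complex in $X(\C)$ of real dimension at most $d$. By Hirsch's theorem it immerses in
$\R^{2d+1}$, and a general immersion is injective on the complex, hence near it. Using a proper function as one more
coordinate gives a proper smooth embedding in $\C^{d+1}$. In the holomorphic category, Eliashberg--Gromov \cite{EG} and
Sch\"urmann \cite{Schurmann} showed that Stein manifolds of dimension $d\ge2$ embed in $\C^{\lfloor 3d/2\rfloor+1}$,
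which is the bound that characteristic classes allow.

Our theorem answers both parts of Question \ref{qu:main} in the negative.

\subsection*{Method}

Fix an odd prime $\ell$. An embedding of $X$ in $\A^N$ supplies equations for the diagonal in $X^\ell$, and hence a
relation in the $K$-theory of $X^\ell$, equivariant for cyclic permutation of the factors. Suppose $X$ is open in a
projective variety $M$, and that the residue fields of all points of $M\setminus X$ contain a fixed large extension of
the ground field. Then the relation yields a congruence between Euler characteristics on $M$, and the congruence is
stronger when $N$ is smaller. This is Proposition \ref{pr:congruence}. The argument uses the power operations of Atiyah
\cite{Atiyah}, and is in the spirit of Rost's degree formula \cite{Merkurjev} and the related divisibility theorems for
Euler characteristics in \cite{Haution, ELW}.

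The hypothesis on $M\setminus X$ has no content over an algebraically closed field $k$. We arrange it over $k(t)$, and
then pass to the total space of a family over $\A^1_k$. This device is borrowed from Mohan Kumar's construction of stably
free modules \cite{MK}.

To make the tangent bundle trivial, we take $M$ to be a cover of a product $Y$ of flag varieties, of degree prime to
$\ell$. A cyclic cover of degree $u$ alters the tangent class by $[L]-[L^u]$. These are the relations of the Adams
conjecture for line bundles \cite{Adams}, which also underlie the calculation of the James numbers in the problem of free
summands \cite{AT, AW}. The outcome is Proposition \ref{pr:reduction}, which bounds the embedding dimension below in
terms of the denominator of a rational number $\beta$, formed from Bernoulli numbers and intersection numbers on $Y$. In
Section \ref{sec:flags} we find line bundles on $Y$ for which this denominator is exponentially large.

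\subsection*{The constant}

The prime $\ell$ gives the constant $1+1/(\ell^2-1)$. We need $\ell$ to be odd because Proposition \ref{pr:tangent}
involves division by $2$. We do not claim that $9/8$ is optimal, and we have not determined where between $9/8$ and $2$
the best constant lies. The examples have large dimension, and we prove nothing about varieties of small dimension.

\section{Conventions and notation}
\label{sec:conventions}

Throughout, $k$ is an infinite field and $\ell$ is an odd prime that is invertible in $k$. The $\ell$-adic valuation on
$\Q$ is written $v$. A \emph{variety} is a geometrically integral separated scheme of finite type over a field. An
\emph{embedding} is a locally closed immersion; it need not be closed. Tensor powers of a line bundle $L$ are written
$L^u$.

\subsection{$K$-theory}

The Grothendieck group of vector bundles on $X$ is $K_0(X)$. If a finite group $C$ acts on $X$, then $G_0^C(X)$ is the
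Grothendieck group of equivariant coherent sheaves. For an invariant closed subscheme $S$, the sequence
\begin{equation}\label{eq:localization}
 G_0^C(S)\to G_0^C(X)\to G_0^C(X\setminus S)\to 0
\end{equation}
is exact \cite[Theorem 2.7]{Thomason}. For a vector bundle or representation $E$, we write
$\lambda_{-1}(E)=\sum_i(-1)^i[\Lambda^iE]$.

\subsection{Bernoulli numbers}

The Bernoulli numbers are defined by $z/(e^z-1)=\sum_{i} B_iz^i/i!$. The Todd class of $\tau\in K_0(X)$ is given in
terms of the Chern character by
\begin{equation}\label{eq:todd}
 \td(\tau)=\exp\Big(-\sum_{i\ge1}\frac{B_i}{i}\ch_i(\tau)\Big).
\end{equation}
We use two classical facts, for $i\ge1$. If $\ell-1$ does not divide $i$, then $B_i/i\in\Zl$; see
\cite[Proposition 15.2.4]{IR} for even $i$, the odd case being trivial. If $(\ell-1)\ell^h$ divides $i$, then
$B_i+1/\ell-1\in\ell^h\Zl$. This is Carlitz's refinement \cite{Carlitz} of the von Staudt--Clausen theorem. Put
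\[ \gamma_i=(\ell^i-1)\frac{B_i}{i}. \]
Since $i\ge 1+v(i)$, the two facts imply the following congruences in $\Q/\Zl$:
\begin{equation}\label{eq:gamma}
 \gamma_i\equiv
 \begin{cases}
  -\dfrac{\ell-1}{\ell i} & \text{if $\ell-1$ divides $i$;}\\[2mm]
  0 & \text{otherwise.}
 \end{cases}
\end{equation}

\section{An obstruction to embedding}
\label{sec:obstruction}

In this section, $F$ is a field containing a primitive $\ell$-th root of unity, and $C$ is the cyclic group of order
$\ell$. All actions of $C$ are $F$-linear.

\subsection{Traces}

Fix a nontrivial character $\omega$ of $C$ over $F$ and a primitive $\ell$-th root of unity $\zeta\in\C$. The
representation ring of $C$ is $\Z[\omega]/(\omega^\ell-1)$. Let $\tr$ be the ring homomorphism from it to $\Z[\zeta]$
that sends $\omega$ to $\zeta$. It vanishes on the regular representation. Let
$W\cong\omega\oplus\dots\oplus\omega^{\ell-1}$ be the augmentation ideal of the regular representation. Then
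\begin{equation}\label{eq:euler}
 \tr\lambda_{-1}(W)=\prod_{i=1}^{\ell-1}(1-\zeta^i)=\ell .
\end{equation}
For a proper $F$-scheme $S$ with an action of $C$, define
\[ \theta: G_0^C(S)\to\Z[\zeta],\qquad \theta(\sh G)=\sum_i(-1)^i\tr H^i(S,\sh G). \]
This homomorphism is compatible with pushforward along finite equivariant morphisms.

\begin{lemma}\label{lem:divisible}
 Let $F_1/F$ be a finite field extension, and let $S$ be a proper $F$-scheme with an action of $C$. Suppose $F_1$ embeds
 over $F$ in the residue field of every point of $S$. Then $\theta$ takes values in $[F_1:F]\,\Z[\zeta]$.
\end{lemma}

\begin{proof}
 We use induction on $\dim S$. Filtering a sheaf $\sh G$ by powers of the nilradical, we may assume $S$ is reduced. Let
 $\nu:S'\to S$ be the normalization. The kernel and cokernel of $\sh G\to\nu_*\nu^*\sh G$ have support of smaller
 dimension, and $S'$ inherits the hypothesis. We may therefore assume that $S$ is normal, and then that $C$ permutes its
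 components transitively.

 The ring $B=H^0(S,\sh O_S)$ is a finite product of fields. Each factor contains a copy of $F_1$, because the function
 field of each component does and $S$ is normal.

 If $C$ acts trivially on $B$, then each isotypic component of $H^i(S,\sh G)$ is a $B$-module. Its dimension over $F$ is
 therefore divisible by $[F_1:F]$.

 Otherwise, $C$ acts by a nontrivial character on some nonzero $b\in B$. By transitivity, $b$ is nonzero on every
 component, and so is a unit. Multiplication by $b$ permutes the $\ell$ isotypic components of $H^i(S,\sh G)$
 cyclically. Hence this representation is a multiple of the regular one, and $\theta(\sh G)=0$.
\end{proof}

\subsection{The diagonal}

For an $F$-scheme $X$, the group $C$ acts on $X^\ell$ by permuting the factors cyclically. Write $\Delta:X\to X^\ell$
for the diagonal.

\begin{lemma}\label{lem:excess}
 Let $X$ be a smooth $F$-variety of dimension $j$ such that $[\Omega_X]=j$ in $K_0(X)$. If $X$ embeds in $\A^{j+c}_F$,
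 then
 \[ \lambda_{-1}(W)^{j+c}\,[\sh O_{X^\ell}]=\lambda_{-1}(W)^{c}\,[\Delta_*\sh O_X]\qquad\text{in } G_0^C(X^\ell). \]
\end{lemma}

\begin{proof}
 This is an instance of the excess intersection formula. Put $N=j+c$. For each of the $N$ coordinate functions on $X$,
 the differences of its $\ell$ pullbacks to $X^\ell$ define an equivariant map $W\otimes\sh O\to\sh O$. Together these
 give a map
 \[ W^{\oplus N}\otimes\sh O_{X^\ell}\to\sh O_{X^\ell}. \]
 Its image is the ideal $\sh I$ of the diagonal, because $X\to\A^N$ is a monomorphism. The associated Koszul complex has
 class $\lambda_{-1}(W)^N[\sh O_{X^\ell}]$.

 Let $\sh E$ be the kernel of the surjection $W^{\oplus N}\otimes\sh O_X\to\sh I/\sh I^2$, and let $\sh H_i$ be the
 homology sheaves of the Koszul complex. The natural equivariant maps $\sh H_1\to\sh E$ and
 $\Lambda^i\sh H_1\to\sh H_i$ are isomorphisms. Indeed, locally along the diagonal there is a basis of
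 $W^{\oplus N}\otimes\sh O$ that maps to a regular sequence followed by zeros.

 We have $\sh I/\sh I^2=W\otimes\Omega_X$, so that $\sh E=W\otimes\sh N$, where $\sh N=\ker(\sh O_X^N\to\Omega_X)$ is the
 conormal bundle. By hypothesis $[\sh N]=c$ in $K_0(X)$, whence $[\Lambda^i\sh N]=\binom ci$. Therefore
 \[ \lambda_{-1}(\sh E)=\prod_{i=1}^{\ell-1}\lambda_{-1}(\omega^i\otimes\sh N)=\prod_{i=1}^{\ell-1}(1-\omega^i)^c
    =\lambda_{-1}(W)^c. \]
 The lemma follows on equating the class of the complex with that of its homology.
\end{proof}

\begin{proposition}\label{pr:congruence}
 Let $M$ be a smooth projective $F$-variety of dimension $j$, and let $X\subseteq M$ be a nonempty open subvariety such
 that $[\Omega_X]=j$ in $K_0(X)$. Suppose a finite extension $F_1/F$ embeds over $F$ in the residue field of every point
 of $M\setminus X$. If $X$ embeds in $\A_F^{j+c}$, then for every line bundle $L$ on $M$,
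 \[ \ell^c\big(\chi(M,L^\ell)-\ell^j\chi(M,L)\big)\equiv 0 \pmod{[F_1:F]}. \]
\end{proposition}

\begin{proof}
 The external power $L^{\boxtimes\ell}$ is an equivariant line bundle on $M^\ell$. Its restriction to the diagonal is
 $L^\ell$ with the trivial action. By Lemma \ref{lem:excess}, the class
 \[ \xi=\lambda_{-1}(W)^c\,[\Delta_*L^\ell]-\lambda_{-1}(W)^{j+c}\,[L^{\boxtimes\ell}]\in G_0^C(M^\ell) \]
 restricts to $0$ on $X^\ell$. By \eqref{eq:localization}, it comes from $S=M^\ell\setminus X^\ell$. Every point of $S$
 maps to $M\setminus X$ under some projection, so Lemma \ref{lem:divisible} shows that
 $\theta(\xi)\in[F_1:F]\,\Z[\zeta]$.

 The cohomology of $L^{\boxtimes\ell}$ is $H^*(M,L)^{\otimes\ell}$. Choose a homogeneous basis of $H^*(M,L)$. The group
 $C$ permutes the tensor products of basis vectors up to sign. Those not of the form $b^{\otimes\ell}$ span a multiple of
 the regular representation. Since $\ell$ is odd, each $b^{\otimes\ell}$ is fixed, and its degree has the same parity as
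 that of $b$. Hence $\theta(L^{\boxtimes\ell})=\chi(M,L)$. With \eqref{eq:euler}, this gives
 \[ \theta(\xi)=\ell^c\chi(M,L^\ell)-\ell^{j+c}\chi(M,L). \]
 An integer that is divisible by $[F_1:F]$ in $\Z[\zeta]$ is divisible by it in $\Z$.
\end{proof}

\section{Varieties with stably trivial tangent bundle}
\label{sec:construction}

Let $\Fl_n$ be the variety of complete flags in $k^n$. Throughout this section, $Y$ is a product of such varieties, of
dimension $j\ge1$, and
\[ r=\lfloor\log_\ell j\rfloor . \]

By the projective bundle theorem, $K_0(Y)$ is a free abelian group of finite rank, spanned by classes of line bundles,
and $\Pic(Y)$ is finitely generated. Write $\Kt\subset K_0(Y)$ for the ideal of classes of rank $0$. It is nilpotent.

Let $L_0,\dots,L_{n-1}$ be the successive quotients of the tautological flag on $\Fl_n$. Then $\sum_\mu[L_\mu]=n$, and the
tangent bundle has class $\sum_{\mu<\nu}[L_\mu^{-1}\otimes L_\nu]$. Expanding the product
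$(\sum_\mu[L_\mu^{-1}])(\sum_\nu[L_\nu])=n^2$, and then summing over the factors of $Y$, we find
\begin{equation}\label{eq:selfdual}
 [T_Y]+[T_Y^\vee]=2j .
\end{equation}

\subsection{Covers}

Let $J\subseteq\Kt$ be the subgroup generated by the classes $[L]-[L^u]$, where $L$ is a line bundle and $u$ is an
integer prime to $\ell$, possibly negative.

\begin{lemma}\label{lem:cover}
 Let $\tau\in J$ and $b\ge1$. There is a smooth projective $k$-variety $M$ and a finite flat morphism $\pi:M\to Y$, of
 degree prime to $\ell$, such that
 \[ [T_M]=\pi^*\big([T_Y]+\tau'\big)\qquad\text{for some }\tau'\in\tau+\ell^b\Kt . \]
\end{lemma}

\begin{proof}
 The units $1+\Kt/\ell^b\Kt$ form a finite $\ell$-group. Hence there is some $b'\ge1$ such that
 $[L^{\ell^{b'}}]\equiv1\pmod{\ell^b\Kt}$ for every line bundle $L$. The class of $[L]-[L^u]$ modulo $\ell^b\Kt$ is
 unchanged if we tensor $L$ with an $\ell^{b'}$-th power, or add a multiple of $\ell^{b'}$ to $u$. Moreover, a submonoid
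 of the finite group $\Kt/\ell^b\Kt$ is a subgroup. Therefore $\tau$ is congruent to a sum
 \[ \tau'=\sum_i\big([A_i]-[A_i^{u_i}]\big), \]
 where the $A_i$ are very ample, and the $u_i$ are positive, prime to $\ell$ and invertible in $k$.

 By Bertini's theorem, there are sections $g_i$ of $A_i^{u_i}$ whose zero loci are smooth and meet transversally. Let $M$
 be the subscheme of the total space of $\bigoplus_iA_i$ defined by the equations $z_i^{u_i}=g_i$, where $z_i$ is the
 tautological section of $A_i$. It is finite and flat over $Y$, of degree $\prod_iu_i$.

 At any point of $M$, the differentials of the equations are independent. Indeed, those with $z_i\ne0$ have nonzero
 derivative with respect to $z_i$, and the remaining $g_i$ vanish transversally. Thus $M$ is smooth, with normal bundle
 $\bigoplus_i\pi^*A_i^{u_i}$, and the formula for $[T_M]$ follows.

 Finally, adjoin the $z_i$ one at a time. The $i$-th equation is an Eisenstein polynomial along the divisor $g_i=0$,
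 over the generic points of which the preceding covers are unramified. Hence $M$ is geometrically integral.
\end{proof}

\begin{proposition}\label{pr:tangent}
 Let $\alpha\in\Kt$. For every sufficiently large integer $a$, there is a smooth projective $k$-variety $M$ and a finite
 flat morphism $\pi:M\to Y$, of degree prime to $\ell$, such that
 \[ [T_M]=j+\pi^*\tau_a\qquad\text{for some }\tau_a\in\ell^a\alpha+\ell^{2a}\Kt . \]
\end{proposition}

\begin{proof}
 Since line bundles span $K_0(Y)$, the group $J$ contains $\tau-\tau^\vee$ and $\tau-\psi^2\tau$ for all
 $\tau\in K_0(Y)$, where $\psi^2$ is the second Adams operation. By \eqref{eq:selfdual},
 \[ 2\big([T_Y]-j\big)=[T_Y]-[T_Y^\vee]\in J . \]
 The eigenvalues of $\psi^2$ on $\Kt\otimes\Q$ are among $2,4,\dots,2^j$, so that $J$ has finite index in $\Kt$. Since
 $\ell$ is odd, it follows that for large $a$ the class $\ell^a\alpha-([T_Y]-j)$ lies in $J\otimes\Zl$, and hence in
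 $J+\ell^{2a}\Kt$. Now apply Lemma \ref{lem:cover} with $b=2a$.
\end{proof}

\subsection{Removing a divisor}

\begin{lemma}\label{lem:open}
 Let $a\ge r$. Let $\pi:M\to Y$ be a finite surjective morphism from a smooth projective $k$-variety such that
 $[T_M]-j\in\pi^*(\ell^a\Kt)$. There is a nonempty affine open subvariety $U\subset M\times\A^1$ with the following
 properties.
 \begin{enumerate}
  \item\label{i:trivial} The pullback of $[T_M]$ to $K_0(U)$ is $j$.
  \item\label{i:points} Let $K$ be an algebraically closed field containing $k$, let $t$ be the coordinate on $\A^1$, and
  put $F=K(t)$. Let $U_F\subset M_F$ be the generic fibre of $U_K\to\A^1_K$. Then the residue field of every point of
  $M_F\setminus U_F$ contains an $\ell^{a-r}$-th root of $t$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Put $q=\ell^a$. Choose finitely many very ample line bundles $A_i$ that generate $\Pic(Y)$, and use the same letters for
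 their pullbacks. Since $\dim Y=j$ and $k$ is infinite, each $A_i$ has sections $g_{i0},\dots,g_{ij}$ without a common
 zero. Let $\phi:M\times\A^1\to M\times\A^1$ be given by $t=z^q$, where $z$ is the coordinate on the source. On the source,
 consider the nonzero sections
 \[ \sigma_i=g_{i0}+g_{i1}z+\dots+g_{ij}z^j \]
 of $A_i$. The norm of $\sigma_i$ along $\phi$ is a nonzero section of $A_i^q$. Let $U$ be the locus where none of these
 norms vanishes. It is affine, since the $A_i$ are ample on $M$.

 The section $\sigma_i$ trivializes $A_i$ on $\phi^{-1}(U)$, and $\phi_*\sh O$ is free of rank $q$. The projection formula
 gives $A_i^{\oplus q}\cong\sh O^{\oplus q}$ on $U$. The classes $[A_i]-1$ generate the ideal $\Kt$, so $q\Kt$ maps to $0$
 in $K_0(U)$. This proves \eqref{i:trivial}.

 Let $\kappa$ be the residue field of a point of $M_F\setminus U_F$. Some $\sigma_i$ vanishes at some point above it, with
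 residue field $\kappa(z)$, where $z^q=t$. Because the $g_{ih}$ have no common zero, $z$ is a root of a nonzero polynomial
 over $\kappa$ of degree at most $j$. The field $\kappa$ contains the $q$-th roots of unity. By Kummer theory, the degree
 $\delta=[\kappa(z):\kappa]$ is a power of $\ell$, and $z^\delta\in\kappa$. Since $\delta\le j$, it divides $\ell^r$.
 Hence $z^{\ell^r}\in\kappa$, which proves \eqref{i:points}.
\end{proof}

\subsection{A numerical criterion}

\begin{notation}\label{not:beta}
 Let $L$ and $H$ be line bundles on $Y$, with first Chern classes $x$ and $y$. Define
 \[ f(s)=\frac1{j!}\int_Y(\ell x+sy)^j=\sum_{i=0}^jf_is^i\in\Q[s],\qquad
    \beta(Y,L,H)=\sum_{i=1}^j\gamma_if_i\in\Q . \]
 The polynomial $f$ is multiplicative under external products of triples $(Y,L,H)$.
\end{notation}

\begin{proposition}\label{pr:reduction}
 Suppose $\beta=\beta(Y,L,H)$ is nonzero. There is a smooth affine $k$-variety $U$ of dimension $j+1$, with stably
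 trivial tangent bundle, such that if $U_K$ embeds in $\A^N_K$ for some field extension $K/k$, then
 \[ N\ge j-v(\beta)-r . \]
\end{proposition}

\begin{proof}
 Consider the function
 \[ P(\tau)=\int_Y\big(e^{\ell x}-\ell^je^{x}\big)\td(\tau),\qquad\tau\in\Kt . \]
 By \eqref{eq:todd}, it is a polynomial function with rational coefficients on the lattice $\Kt$. We have $P(0)=0$. The
 value of the linear part of $P$ at $\alpha=[H]-1$ is
 \[ -\sum_{i=1}^j\frac{B_i}{i}\,(\ell^{j-i}-\ell^j)\int_Y\frac{x^{j-i}y^i}{(j-i)!\,i!}
    =\sum_{i=1}^j(\ell^i-1)\frac{B_i}{i}f_i=\beta . \]
 Hence there is a constant $a_0$, independent of $a$, such that
 \[ v\big(P(\tau)-\ell^a\beta\big)\ge 2a-a_0\qquad\text{for all }\tau\in\ell^a\alpha+\ell^{2a}\Kt . \]
 Choose $a\ge r$ so large that $a>a_0+v(\beta)$ and Proposition \ref{pr:tangent} applies to $\alpha$. Let $\pi:M\to Y$ and
 $\tau_a$ be given by that proposition. The Hirzebruch--Riemann--Roch theorem gives
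 \[ \chi(M,\pi^*L^\ell)-\ell^j\chi(M,\pi^*L)=\deg(\pi)\,P(\tau_a), \]
 and this integer has valuation exactly $a+v(\beta)$.

 Let $U\subset M\times\A^1$ be given by Lemma \ref{lem:open}. Then $[T_U]=j+1$, and since $U$ is affine, $T_U$ is stably
 trivial. Suppose $\iota:U_K\to\A^N_K$ is an embedding. We may assume $K$ is algebraically closed. Then $(\iota,t)$ is an
 embedding of $U_K$ in $\A^N_K\times\A^1_K$ over $\A^1_K$, so $U_F$ embeds in $\A^N_F$, where $F=K(t)$.

 By Lemma \ref{lem:open}, Proposition \ref{pr:congruence} applies to $U_F\subset M_F$, with $c=N-j$ and with $F_1$ the
 extension of degree $\ell^{a-r}$ obtained by adjoining an $\ell^{a-r}$-th root of $t$. It gives
 \[ (N-j)+a+v(\beta)\ge a-r . \qedhere \]
\end{proof}

\section{Calculation of the obstruction}
\label{sec:flags}

It remains to find triples $(Y,L,H)$ for which $v(\beta)$ is very negative.

\subsection{A single flag variety}

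Fix an integer $e\ge1$, and put
\[ n=\ell^{2e+1},\qquad j_n=\dim\Fl_n=\binom n2,\qquad g_n=\frac n2\sum_{i=1}^{e}\Big(\frac{n}{\ell^{2i}}-1\Big). \]
Observe that
\begin{equation}\label{eq:limit}
 \frac{g_n}{j_n}=\sum_{i=1}^e\frac{n\ell^{-2i}-1}{n-1}\longrightarrow\frac1{\ell^2-1}\qquad\text{as }e\to\infty .
\end{equation}

\begin{lemma}\label{lem:block}
 There are line bundles $L$ and $H$ on $\Fl_n$ for which the polynomial $f$ of Notation \ref{not:beta} is a unit of $\Zl$
 times $\ell^{-g_n}\varphi(s)$, where $\varphi\in\Zl[s]$ satisfies
 \[ \varphi(s)\equiv s^{p_1}(1-s^{\ell-1})^{p_2}\pmod\ell \]
 for some integers $p_1\ge1$ and $p_2\ge0$.
\end{lemma}

\begin{proof}
 For $0\le\mu<n$, write $\mu=\sum_{i=0}^{2e}\mu_i\ell^i$ in base $\ell$. Separate the odd and even digits by setting
 \[ x_\mu=\sum_{i=1}^e\mu_{2i-1}\ell^{i-1},\qquad y_\mu=\sum_{i=0}^e\mu_{2i}\ell^i . \]
 Let $L=\bigotimes_\mu L_\mu^{x_\mu}$ and $H=\bigotimes_\mu L_\mu^{y_\mu}$. The top self-intersection of a line bundle on
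 $\Fl_n$, divided by $j_n!$, is the leading term of Weyl's dimension formula. Hence
 \[ f(s)=\pm\prod_{\mu<\nu}\frac{\ell(x_\nu-x_\mu)+s(y_\nu-y_\mu)}{\nu-\mu}. \]
 We examine the factors one at a time. The valuation $v(\nu-\mu)$ is the first position at which the digits of $\mu$ and
 $\nu$ differ.

 If $v(\nu-\mu)=2i$, then the numerator is $\ell^i$ times a polynomial congruent modulo $\ell$ to
 $(\nu_{2i}-\mu_{2i})s$. This is a nonzero multiple of $s$. Let $p_1$ be the number of pairs of this kind; it is positive.

 If $v(\nu-\mu)=2i-1$, where $1\le i\le e$, then the numerator is $\ell^i$ times a polynomial congruent modulo $\ell$ to
 \[ (\nu_{2i-1}-\mu_{2i-1})+(\nu_{2i}-\mu_{2i})s . \]
 This is a nonzero multiple of $1+\rho s$ for a unique $\rho\in\FF_\ell$, which depends only on the unordered pair
 $\{\mu,\nu\}$. Consider the permutation of $\{0,\dots,n-1\}$ that adds digit $2i-1$ to digit $2i$ modulo $\ell$. It
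 preserves the set of such pairs and increases $\rho$ by $1$. Therefore all values of $\rho$ occur equally often. Since
 \[ \prod_{\rho\in\FF_\ell}(1+\rho s)=1-s^{\ell-1}, \]
 these pairs contribute a power of $1-s^{\ell-1}$.

 In both cases, the factor indexed by $(\mu,\nu)$ contributes $\ell^{-\lfloor v(\nu-\mu)/2\rfloor}$ to the content of $f$.
 The sum of the integers $\lfloor v(\nu-\mu)/2\rfloor$ is the sum, over $1\le i\le e$, of the number of pairs that are
 congruent modulo $\ell^{2i}$. This is $g_n$.
\end{proof}

\begin{example}
 For $\ell=3$ and $e=1$, we have $n=27$, $j_n=351$ and $g_n=27$. This case alone leads to the constant $1+1/13$ in the main
 theorem.
\end{example}

\subsection{Products}

The polynomial $f$ of a power of $\Fl_n$ has very large denominators. We must check that they do not cancel in the sum
defining $\beta$.

Let
\[ Y=(\Fl_n)^m\times(\PP^1)^h,\qquad j=mj_n+h,\qquad r=\lfloor\log_\ell j\rfloor . \]
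On each factor $\Fl_n$, take the line bundles of Lemma \ref{lem:block}. On each factor $\PP^1=\Fl_2$, take $L=\sh O(1)$ and
$H=\sh O$. Write $L$ and $H$ again for the external products.

\begin{proposition}\label{pr:beta}
 Let $w$ be an integer with $2w\ge r$, and suppose $m$ is a positive multiple of $(\ell-1)\ell^w$. Then
 $\beta=\beta(Y,L,H)$ is nonzero, and
 \[ v(\beta)\le h-mg_n-w-1 . \]
\end{proposition}

\begin{proof}
 Let $\Gamma$ be the linear functional on polynomials of degree at most $j$ given by $\Gamma(1)=0$ and
 $\Gamma(s^i)=\gamma_i$. Each factor $\PP^1$ multiplies $f$ by $\ell$. Hence $\beta$ is a unit of $\Zl$ times
 $\ell^{h-mg_n}\Gamma(\varphi^m)$, and it suffices to show that $v(\Gamma(\varphi^m))\le-w-1$.

 Since $\ell^w$ divides $m$, Lemma \ref{lem:block} implies that
 \[ \varphi^m=\psi+\ell^{w+1}\eta,\qquad \psi=s^{p_1m}(1-s^{\ell-1})^{p_2m}, \]
 where $\eta\in\Zl[s]$. Both $\psi$ and $\eta$ have degree at most $j$. By \eqref{eq:gamma}, we have $v(\gamma_i)\ge-1-r$ for
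 $1\le i\le j$. Therefore
 \begin{equation}\label{eq:error}
  v\big(\Gamma(\ell^{w+1}\eta)\big)\ge w-r\ge-w .
 \end{equation}

 Put $A=p_1m/(\ell-1)$ and $Q=p_2m$. Then $A$ is a positive integer divisible by $\ell^w$, and
 \[ \psi=\sum_{i=0}^Q(-1)^i\binom Qi s^{(\ell-1)(A+i)} . \]
 By \eqref{eq:gamma}, we have the following congruence modulo $\Zl$:
 \[ \Gamma(\psi)\equiv-\frac1\ell\sum_{i=0}^Q\binom Qi\frac{(-1)^i}{A+i}
    =-\frac1\ell\int_0^1z^{A-1}(1-z)^Q\,dz=-\frac{1}{\ell A\binom{A+Q}{Q}} . \]
 Thus $v(\Gamma(\psi))\le-w-1$. By \eqref{eq:error}, the other term cannot cancel this one.
\end{proof}

\section{The main result}

Propositions \ref{pr:reduction} and \ref{pr:beta} combine to give our theorem. The statement in the introduction follows
by taking $\ell=3$, or $\ell=5$ in characteristic $3$.

\begin{theorem}\label{th:main}
 Let $k$ be an infinite field, let $\ell$ be an odd prime invertible in $k$, and let $\epsilon>0$. For every sufficiently
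 large integer $d$, there is a smooth affine $k$-variety $X$ of dimension $d$ such that:
 \begin{enumerate}
  \item the tangent bundle of $X$ is trivial;
  \item if $K/k$ is a field extension and $X_K$ admits a locally closed embedding in $\A^N_K$, then
  \[ N>\Big(1+\frac1{\ell^2-1}-\epsilon\Big)d . \]
 \end{enumerate}
\end{theorem}

\begin{proof}
 Using \eqref{eq:limit}, fix $n=\ell^{2e+1}$ such that $g_n/j_n>1/(\ell^2-1)-\epsilon/2$. Given $d$, put
 \[ j=d-2,\qquad r=\lfloor\log_\ell j\rfloor,\qquad w=\lceil r/2\rceil . \]
 Let $m$ be the largest multiple of $(\ell-1)\ell^w$ for which $mj_n\le j$, and let $h=j-mj_n$. Then
 \[ 0\le h<j_n(\ell-1)\ell^w=O(\sqrt d\,), \]
 where the implied constant depends only on $\ell$ and $n$. In particular, $m$ is positive when $d$ is large.

 Apply Proposition \ref{pr:reduction} to the triple $(Y,L,H)$ of Proposition \ref{pr:beta}, to obtain a smooth affine
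 variety $U$ of dimension $d-1$. Let $X=U\times\A^1$. The bundle $T_U\oplus\sh O_U$ is stably trivial of rank greater than
 $\dim U$, so it is trivial by Bass's cancellation theorem \cite[\S 9]{Bass}. Its pullback to $X$ is $T_X$.

 An embedding of $X_K$ in $\A^N_K$ restricts to an embedding of $U_K$. Therefore
 \[ N\ge j+mg_n-h+w+1-r=\Big(1+\frac{g_n}{j_n}\Big)d-O(\sqrt d\,), \]
 and this exceeds $(1+1/(\ell^2-1)-\epsilon)d$ once $d$ is large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams, \emph{On the groups $J(X)$. I}, Topology \textbf{2} (1963), 181--195.

\bibitem{AW} J.~F. Adams and G.~Walker, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{61}
(1965), 81--103.

\bibitem{Atiyah} M.~F. Atiyah, \emph{Power operations in $K$-theory}, Quart. J. Math. Oxford (2) \textbf{17} (1966),
165--193.

\bibitem{AT} M.~F. Atiyah and J.~A. Todd, \emph{On complex Stiefel manifolds}, Proc. Cambridge Philos. Soc. \textbf{56}
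(1960), 342--353.

\bibitem{Bass} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem{BMS} S.~Bloch, M.~P. Murthy and L.~Szpiro, \emph{Zero cycles and the number of generators of ideals}, M\'em. Soc.
Math. France (N.S.) \textbf{38} (1989), 51--74.

\bibitem{Carlitz} L.~Carlitz, \emph{Some congruences for the Bernoulli numbers}, Amer. J. Math. \textbf{75} (1953),
163--172.

\bibitem{EG} Y.~Eliashberg and M.~Gromov, \emph{Embeddings of Stein manifolds of dimension $n$ into the affine space of
dimension $3n/2+1$}, Ann. of Math. (2) \textbf{136} (1992), 123--135.

\bibitem{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler
characteristic of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem{FvS} P.~Feller and I.~van Santen, \emph{Existence of embeddings of smooth varieties into linear algebraic groups},
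J. Algebraic Geom. \textbf{32} (2023), 729--786.

\bibitem{GW1} W.~S. Gant and B.~Williams, \emph{Free summands of stably free modules}, arXiv:2409.15445.

\bibitem{GW2} W.~S. Gant and B.~Williams, \emph{Motivic homotopy groups of spheres and free summands of stably free
modules}, arXiv:2510.10033.

\bibitem{Haution} O.~Haution, \emph{Degree formula for the Euler characteristic}, Proc. Amer. Math. Soc. \textbf{141}
(2013), 1863--1869.

\bibitem{Holme} A.~Holme, \emph{Embedding-obstruction for singular algebraic varieties in $\PP^N$}, Acta Math. \textbf{135}
(1975), 155--185.

\bibitem{IR} K.~Ireland and M.~Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Graduate Texts in
Mathematics 84, Springer, 1990.

\bibitem{Kaliman} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to
automorphisms of $k^n$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 325--334.

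\bibitem{Merkurjev} A.~Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. \textbf{565}
(2003), 13--26.

\bibitem{MK} N.~Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. \textbf{107} (1985), 1439--1444.

\bibitem{Raynaud} M.~Raynaud, \emph{Modules projectifs universels}, Invent. Math. \textbf{6} (1968), 1--26.

\bibitem{Sathaye} A.~Sathaye, \emph{On planar curves}, Amer. J. Math. \textbf{99} (1977), 1105--1135.

\bibitem{Schurmann} J.~Sch\"urmann, \emph{Embeddings of Stein spaces into affine spaces of minimal dimension}, Math. Ann.
\textbf{307} (1997), 381--399.

\bibitem{Srinivas} V.~Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. \textbf{289} (1991),
125--132.

\bibitem{Thomason} R.~W. Thomason, \emph{Algebraic $K$-theory of group scheme actions}, in Algebraic topology and algebraic
$K$-theory, Ann. of Math. Stud. 113, Princeton Univ. Press, 1987, 539--563.

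\end{thebibliography}
\end{document}
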